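\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label=(\alph*)}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Neg}{Neg}
\DeclareMathOperator{\NS}{NS}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{LEM}{Lemma}[section]
\newtheorem{THM}[LEM]{Theorem}
\newtheorem{PROP}[LEM]{Proposition}
\newtheorem{THMA}{Theorem}
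\renewcommand{\theTHMA}{\Alph{THMA}}
\newtheorem{CORA}[THMA]{Corollary}
\theoremstyle{definition}
\newtheorem{DEF}[LEM]{Definition}
\newtheorem{EXM}[LEM]{Example}
\newtheorem{REM}[LEM]{Remark}

\begin{document}

\title{Topological rigidity of algebraic surfaces over $\Fp$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14A10; Secondary 14C20, 14G15, 14J10}

\begin{abstract}
A projective surface is topologically rigid if its Zariski topological space determines it up to purely inseparable morphisms. Wiegand and Krauter showed that the projective plane over $\Fp$ is far from rigid: its topology does not even depend on $p$. We prove that a normal projective surface over $\Fp$ is nevertheless rigid as soon as it admits a fibration onto a curve. It is also rigid if it has infinitely many negative curves, unless almost all of them are tangent to a single foliation. Conversely, surfaces with no fibration and only finitely many negative curves are never rigid, and we classify them up to homeomorphism.
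\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is concerned with recognising a surface $X$ from its Zariski topological space $|X|$, i.e.\ from the knowledge of which points lie on which curves. By a \emph{surface} we mean a normal projective surface over an algebraically closed field. We call a surface $X$ of positive characteristic \emph{rigid} if every homeomorphism $|X|\to|X'|$ onto a surface, over an arbitrary algebraically closed field, is induced by an isomorphism of schemes $X^{\perf}\to (X')^{\perf}$. Perfections cannot be avoided here, since finite purely inseparable morphisms are homeomorphisms.

Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS} proved that in characteristic zero the Zariski topology determines normal projective varieties of dimension at least four, and of dimension at least two if the ground field is uncountable. Surfaces over $\Fp$ are the standard counterexamples to such statements. Wiegand and Krauter \cite{WK} showed that the space $|\bP^2_{\Fp}|$ is independent of $p$. More generally, every surface over $\Fp$ on which any two curves meet is homeomorphic to the plane \cite{KLOS}, and affine surfaces over $\Fp$ are all homeomorphic to each other \cite{Wie}. The reason is that numerically trivial line bundles over $\Fp$ are torsion, so that the incidence of finitely many curves is subject to almost no constraint. To our knowledge, no surface over $\Fp$ was known to be rigid.

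Our starting point is the work of Bodzenta, Pe{\l}ka and Wei{\ss}mann \cite{BPW}. While studying the reconstruction of surfaces from reflexive sheaves \cite{BB}, they were led to Mumford's question of when a curve of self-intersection zero is a fibre of a \emph{fibration}, that is, of a morphism with connected fibres onto a smooth curve. Curves for which the answer is negative are called \emph{false fibres}; they exist also over $\Fp$ \cite{Tot09}. By \cite[Theorem B]{BPW}, cf.\ \cite{Tot00,BPS}, at most two false fibres can be pairwise disjoint. So the topology of $X$ detects whether a fibration exists. We show that over $\Fp$ one fibration is enough for the topology to detect everything.

A curve is \emph{negative} if its self-intersection number is negative.

\begin{THMA}[Theorem \ref{thm:rigid}]\label{thm:A}
Let $X$ be a surface over $\Fp$. Assume that one of the following holds.
\begin{enumerate}
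\item\label{item:A-fibration} The surface $X$ admits a fibration.
\item\label{item:A-negative} For every foliation $\cF$ on $X$ there are infinitely many negative curves not tangent to $\cF$.
\end{enumerate}
Then $X$ is rigid.
\end{THMA}

For instance, $\bP^1\times\bP^1$ is rigid, and so is the blowup of $\bP^2$ at one point. In fact, $\bP^2$ is the only smooth rational or ruled surface over $\Fp$ which is not rigid. Example \ref{ex:Jacobian} gives a rigid surface with no fibration.

Our second result goes in the opposite direction. Let $\Neg(X)$ be the union of the negative curves on $X$.

\begin{THMA}[Theorem \ref{thm:flexible}]\label{thm:B}
Let $X$ and $X'$ be surfaces over $\Fp$ and $\overline{\mathbb{F}}_{p'}$, respectively, each with no fibration and finitely many negative curves. Then $|X|$ and $|X'|$ are homeomorphic if and only if there is a homeomorphism $\Neg(X)\to\Neg(X')$ under which negative definite unions of curves correspond to each other. Moreover, $X$ is not rigid.
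\end{THMA}

Thus the homeomorphism type of such a surface is a finite combinatorial object. The case $\Neg(X)=\emptyset$ is the one treated in \cite{WK,KLOS}. Together, the two theorems give the following dichotomy.

\begin{CORA}\label{cor:C}
Let $X$ be a surface over $\Fp$ with finitely many negative curves, e.g.\ one of Picard number at most two. Then $X$ is rigid if and only if it admits a fibration.
\end{CORA}

One case is not decided here. It concerns surfaces with no fibration and infinitely many negative curves, almost all of which are tangent to one foliation, and remain so on every purely inseparable cover (Remark \ref{rem:open}). We know no example of such a surface.

The difficulty in Theorem \ref{thm:A} is that a homeomorphism preserves the number of common points of two curves, but not their intersection number, and over $\Fp$ the two can be arbitrarily far apart. We single out \emph{tame} sets of curves, on which the genus grows at most linearly with the degree. On a tame set the degree can be bounded by counting points on finitely many test curves (Lemma \ref{lem:counting}). We then give two criteria for tameness which also involve only counting points: on the fibres of a fibration (Proposition \ref{prop:fibration}), or on the negative curves (Proposition \ref{prop:negative}). The second one rests on the following observation, valid in any characteristic. If $\gamma$ is a nef class with $\gamma^2=0$, then every curve $C$ is preserved by a vector field whose $\gamma$-degree is only about half that of $C$. It follows from these criteria that homeomorphisms respect boundedness of degrees, hence pencils, and four pencils suffice to recover the ground field.

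The strategy of recognising pencils by counting points on test curves comes from \cite{KLOS}. The use of an interpretable field in the last step follows Zilber \cite{Zil}, and the proof of Theorem \ref{thm:B} extends the back-and-forth method of \cite{WK,Wie}.

\subsection*{Structure of the paper}
Section \ref{sec:disjoint} collects basic facts on disjoint curves. Tame sets are introduced in Section \ref{sec:tame}, where we prove the two criteria mentioned above. Theorem \ref{thm:A} is proved in Section \ref{sec:rigid}, and Theorem \ref{thm:B} in Section \ref{sec:flexible}. Section \ref{sec:examples} contains examples.

\subsection*{Notation}
Curves are integral and closed, and points are closed. \emph{Almost all} means all but finitely many. For each surface $X$ we fix a non-degenerate embedding $X\subseteq\bP^N$ with hyperplane class $H$, and put $\deg C=H\cdot C$. A set of curves is \emph{bounded} if their degrees are bounded. We also fix a resolution $\mu\colon S\to X$, and write $\wt{C}$ for the strict transform of a curve $C$. Intersection numbers on $X$ are those of Mumford \cite{Mum}, so $\wt{C}^2\leq C^2$.

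A \emph{foliation} on $X$ is a saturated subsheaf of $T_S$ of rank one. A curve $C$ is \emph{tangent} to it if its local generators preserve the ideal of $\wt{C}$. Two distinct foliations are generically transverse, so only finitely many curves are tangent to both.

\section{Disjoint curves}\label{sec:disjoint}

In this section we record the consequences of the Hodge Index Theorem that we need, and a criterion for a set of curves to lie in a pencil.

Two estimates are used throughout. By B\'ezout's inequality, distinct curves $C,D\subseteq X$ satisfy
\begin{equation}\label{eq:Bezout}
\#(C\cap D)\leq \deg C\cdot\deg D.
\end{equation}
Next, for every divisor $B$ on $S$ there is a constant $c_B$ such that
\begin{equation}\label{eq:degree}
|B\cdot\wt{C}|\leq c_B\deg C\quad\text{for all curves }C\subseteq X.
\end{equation}
Indeed, for $m\gg0$ both $m\mu^*H+B$ and $m\mu^*H-B$ are linearly equivalent to effective divisors, and these have finitely many components. In particular, the strict transforms of a bounded set of curves lie in finitely many numerical classes.

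\subsection{Thin curves}
We call a curve \emph{thin} if it is disjoint from infinitely many curves. This property is preserved by homeomorphisms.

\begin{LEM}\label{lem:thin}
Let $X$ be a surface.
\begin{enumerate}
\item\label{item:thin} Every thin curve $C$ satisfies $C^2\leq0$.
\end{enumerate}
If $X$ is defined over $\Fp$, then the following hold as well.
\begin{enumerate}[resume]
\item\label{item:Artin} Every negative definite union of curves $E$ is the exceptional locus of a birational morphism onto a projective surface. In particular, $E$ is disjoint from infinitely many curves, and negative curves are thin.
\item\label{item:two} Let $D,F$ be disjoint non-zero effective divisors with $D^2\geq 0$ and $F^2\geq0$. Then their supports are the supports of two fibres of a morphism $X\to\bP^1$.
\item\label{item:definite} If $X$ has no fibration and $D$ is a curve with $D^2\geq0$, then every finite union of curves disjoint from $D$ is negative definite.
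\end{enumerate}
\end{LEM}

\begin{proof}
\ref{item:thin} If $C^2>0$, then the curves disjoint from $C$ span a negative definite subspace of the numerical classes. They are linearly independent there: if two effective divisors without common components are numerically equivalent, their self-intersection is non-negative, so in this subspace both vanish. Hence there are finitely many of them.

\ref{item:Artin} This is Artin's theorem \cite[Theorem 2.9]{Art}, see also \cite[Theorem 14.21]{Bad}, applied to the union of $\mu^{-1}(E)$ and the exceptional divisor of $\mu$. General hyperplane sections of the contracted surface miss the image of $E$.

\ref{item:two} By the Hodge Index Theorem, $\mu^*D$ and $\mu^*F$ are numerically proportional. Numerically trivial line bundles over $\Fp$ are torsion, so $mD-m'F$ is the divisor of a rational function for some $m,m'>0$. Its zeros and poles are disjoint, so it is a morphism.

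\ref{item:definite} Otherwise these curves support a non-zero divisor of non-negative self-intersection. Replacing it by its positive or its negative part, we can assume that it is effective. Now \ref{item:two} and the Stein factorisation give a fibration.
\end{proof}

\subsection{Pencils}

\begin{LEM}[Bounded sets of disjoint curves lie in pencils]\label{lem:pencil}
Let $X$ be a surface over $\Fp$, and let $P\subseteq X$ be a finite set. Let $\cC$ be an infinite bounded set of curves which are pairwise disjoint outside $P$. Then there are a birational morphism $Y\to X$ and a fibration $h\colon Y\to B$ which contracts the strict transform of every member of $\cC$.
\end{LEM}

\begin{proof}
Start with $Y=S$, and choose an infinite subset $\cC_0\subseteq\cC$ whose strict transforms have the same numerical class $\Gamma$. Clearly $\Gamma^2\geq0$.

Assume $\Gamma^2>0$, and fix one member of $\cC_0$. On $Y$ it meets all the others, at points lying over $P$, and it has only finitely many such points. Hence infinitely many members pass through one point. Blow it up, and shrink $\cC_0$ to an infinite set of members having the same positive multiplicity there. This lowers $\Gamma^2$. After finitely many steps $\Gamma^2=0$, so the members of $\cC_0$ are pairwise disjoint on $Y$.

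By Lemma \ref{lem:thin}\ref{item:two}, there is a fibration $h$ which contracts all of them. Almost all fibres of $h$ are irreducible, so infinitely many members of $\cC_0$ support fibres. A member of $\cC$ not contracted by $h$ would meet each of these fibres at a point over $P$. But it has only finitely many such points.
\end{proof}

\section{Tame sets of curves}\label{sec:tame}

In this section the ground field $k$ is an arbitrary algebraically closed field. For a curve $C$ with normalisation $C^\nu$, let $r_x$ be the number of branches of $C$ at $x$, and put
\[
g^+(C)=g(C^\nu)+\sum_{x\in C}(r_x-1).
\]
This number is at most the arithmetic genus of $C$.

\begin{DEF}
A set $\cC$ of curves on a surface is \emph{tame} if there is a constant $c$ such that $g^+(C)\leq c\deg C$ for all $C\in\cC$.
\end{DEF}

We first show that on a tame set the degree is controlled by the topology. The rest of the section is devoted to criteria for tameness.

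\subsection{Counting points}

\begin{LEM}[Test curves]\label{lem:counting}
Let $\cC$ be a tame set of curves on a surface $X$. Then there is a finite union of curves $G\subseteq X$ such that $\deg C\leq\#(G\cap C)$ for every $C\in\cC$.
\end{LEM}

\begin{proof}
Let $s_0,\dots,s_N$ be the coordinates of $\bP^N$, and put $u_i=s_i/s_0$. Assume $g^+(C)\leq c\deg C$ for $C\in\cC$. Choose an integer $M$ with $M-2\geq2N(2c+1)$, and distinct elements $a_1,\dots,a_M\in k$. Let $G$ be the union of the hyperplane sections
\[
s_0=0,\qquad s_i=a_ms_0,\qquad s_i+s_j=a_ms_0\qquad(1\leq i,j\leq N,\ i\neq j,\ 1\leq m\leq M).
\]

Take $C\in\cC$ not contained in $G$. We claim that one of the functions $u_i$, $u_i+u_j$ defines a separable morphism $u\colon C^\nu\to\bP^1$ of degree $d\geq\deg C/2N$. Indeed, $\deg C\leq\sum_i\deg(u_i|_C)$, so some $u_i$ has degree at least $\deg C/N$ on $C$. The functions $u_1,\dots,u_N$ generate $k(C)$, so some $u_j$ is separable on $C$. If $u_i$ is not separable, then $u_j$ and $u_i+u_j$ both are, and the sum of their degrees is at least $\deg(u_i|_C)$. This proves the claim.

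By the Riemann--Hurwitz formula, the set $u^{-1}\{a_1,\dots,a_M\}$ has at least $(M-2)d-2g(C^\nu)$ points. All of them map to $G\cap C$. Therefore
\[
\#(G\cap C)\geq(M-2)d-2g^+(C)\geq(2c+1)\deg C-2c\deg C=\deg C.\qedhere
\]
\end{proof}

\begin{LEM}\label{lem:small-square}
For every constant $c$, the curves $C\subseteq X$ with $\wt{C}^2\leq c\deg C$ form a tame set. In particular, the set of thin curves is tame.
\end{LEM}

\begin{proof}
By the adjunction formula and \eqref{eq:degree}, the arithmetic genus of $\wt{C}$ is at most a constant multiple of $\deg C$. At each of the finitely many singular points of $X$, the curve $C$ has at most $\deg C$ branches. Elsewhere we may assume that $\mu$ is an isomorphism. The last statement follows from Lemma \ref{lem:thin}\ref{item:thin}.
\end{proof}

\subsection{Curves with few points on the fibres}

The topology sees only the separable degree of a curve over the base of a fibration. This turns out to be enough, by the argument of the Castelnuovo--Severi inequality.

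\begin{PROP}\label{prop:fibration}
Let $f\colon X\to B$ be a fibration, and let $d$ be an integer. Then the curves which meet infinitely many fibres of $f$ in at most $d$ points form a tame set.
\end{PROP}

\begin{proof}
Curves contained in fibres are thin, so by Lemma \ref{lem:small-square} we can assume that $C$ dominates $B$. Factor $C^\nu\to B$ as a separable morphism $C^\nu\to B_1$ of degree $e$, followed by a purely inseparable morphism $B_1\to B$ of smooth curves. Then $g(B_1)=g(B)$. The curve $C$ meets almost every fibre in exactly $e$ points, so $e\leq d$.

Let $u\colon C\to\bP^1$ be the projection from a general linear subspace of codimension two. It has degree $\deg C$, and it separates the $e$ points of a chosen unramified fibre of $C^\nu\to B_1$ lying over the smooth locus of $C$. Hence $C^\nu\to B_1\times\bP^1$ is birational onto its image $\overline{C}$. Since $B_1\to B$ is bijective, branches through one point of $C$ map to one point of $\overline{C}$. Adjunction on $B_1\times\bP^1$ now gives
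\[
g^+(C)\leq g^+(\overline{C})\leq p_a(\overline{C})=e\,g(B)+(e-1)(\deg C-1)\leq d\,(g(B)+1)\deg C.\qedhere
\]
\end{proof}

\subsection{Curves with few points on the negative curves}

We need two lemmas about vector fields on the smooth surface $S$. A section $v$ of $T_S(B)$, for a divisor $B$, is locally a derivation of $\cO_S$, well defined up to a unit.

\begin{LEM}[A vector field of half the degree]\label{lem:vector-field}
Let $\gamma$ be a non-zero nef real class on $S$ with $\gamma^2=0$. Then there is a constant $c_1$ with the following property. For every curve $C\subseteq S$ there are a divisor $B$ with
\[
B\cdot\gamma\leq\tfrac12\,C\cdot\gamma+c_1
\]
and a non-zero section $v$ of $T_S(B)$ which preserves the ideal of $C$.
\end{LEM}

\begin{proof}
The vector fields preserving the ideal of $C$ form the kernel $\cT$ of $T_S\to\cO_C(C)$. This sheaf is reflexive, hence locally free of rank two, and $c_1(\cT)=-K_S-C$. By the Riemann--Roch theorem,
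\[
\chi(\cT(B))=\chi(\cT)+B^2-B\cdot(2K_S+C)=\bigl(B-K_S-\tfrac12C\bigr)^2+\mathrm{const},
\]
where the constant depends on $C$ but not on $B$.

Fix a compact subset $\Theta$ of the ample cone whose translates by integral classes cover $\NS(S)_{\mathbb{R}}$. For every $t>0$ there are a divisor $B_t$ and a class $\Lambda_t\in\Theta$ such that
\[
B_t\equiv K_S+\tfrac12C+\Lambda_t+t\gamma.
\]
The function $\Lambda\mapsto\Lambda\cdot\gamma$ has a positive minimum on $\Theta$. Since $(\Lambda_t+t\gamma)^2\geq2t\,\Lambda_t\cdot\gamma$, we get $\chi(\cT(B_t))>0$ for $t\gg0$. Furthermore, the degree of $B_t$ with respect to an ample class tends to infinity, so $H^2(\cT(B_t))=\operatorname{Hom}(\cT(B_t),\omega_S)^\vee$ vanishes for $t\gg0$. Thus $\cT(B_t)$ has a non-zero section.

Because $\gamma^2=0$, the term $t\gamma$ does not contribute to $B_t\cdot\gamma$. So we can take $c_1=K_S\cdot\gamma+\max_{\Lambda\in\Theta}\Lambda\cdot\gamma$, which is independent of $C$.
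\end{proof}

The next lemma uses the usual formula for the number of tangencies between a curve and a foliation, cf.\ \cite[Chapter 2]{Bru}.

\begin{LEM}[Counting tangencies]\label{lem:tangency}
Let $C\subseteq S$ be a curve, and let $v$ be a section of $T_S(B)$ which preserves its ideal. Then there is a constant $e$ such that
\[
C\cdot Z-\#(C\cap Z)\leq B\cdot Z+Z^2+e
\]
for every curve $Z\subseteq S$ whose ideal is not preserved by $v$.
\end{LEM}

\begin{proof}
Let $z$ denote local equations of $Z$. The restrictions of the functions $v(z)$ to $Z$ glue to a non-zero section of $\cO_Z(B+Z)$. Its zero scheme has length $B\cdot Z+Z^2$. For $x\in C\cap Z$ put $R=\cO_{C,x}$. The local ring of the zero scheme at $x$ surjects onto $R/(z,v(z))$, so it is enough to bound the length of the latter from below. Note that $v$ induces a derivation of $R$.

If $C$ is smooth at $x$, then $\ord v(z)\geq\ord z-1$ in $R$. Hence the length is at least $(C\cdot Z)_x-1$.

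If $C$ is singular at $x$, let $\overline{R}$ be the normalisation of $R$. On each branch $w$, with uniformiser $t_w$, the derivation equals $\alpha_w\,d/dt_w$ for some rational function $\alpha_w$ independent of $Z$. So $\ord_wv(z)\geq\ord_wz-e_w$ for some $e_w\geq0$ independent of $Z$. It follows that
\[
\length R/(z,v(z))\geq\length\overline{R}/(z,v(z))-\length\overline{R}/R\geq(C\cdot Z)_x-\sum_we_w-\length\overline{R}/R.
\]
We conclude by summing over $x$, as $C$ has finitely many singular points.
\end{proof}

Assume that $X$ has infinitely many negative curves. They have distinct numerical classes on $S$, so only finitely many have a given degree. By \eqref{eq:degree}, every infinite set of them contains a sequence of distinct curves $Z_n$ such that $\wt{Z}_n/\deg Z_n$ converges to a real class $\gamma$. We call it a \emph{convergent sequence with limit} $\gamma$. Every curve meets almost all $\wt{Z}_n$ non-negatively, so $\gamma$ is nef. Since $\wt{Z}_n^2<0$, we get $\gamma^2=0$. Lastly, $\gamma\cdot\mu^*H=1$.

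\begin{PROP}\label{prop:half}
Let $(Z_n)$ be a convergent sequence of negative curves on $X$ with limit $\gamma$. Then there is a constant $c_0$ such that for every curve $C\subseteq X$, either
\begin{equation}\label{eq:half}
\wt{C}\cdot\gamma\leq2\limsup_{n\to\infty}\frac{\#(C\cap Z_n)}{\deg Z_n}+c_0,
\end{equation}
or some foliation is tangent to $C$ and to almost all $Z_n$.
\end{PROP}

\begin{proof}
Let $B$ and $v$ be given by Lemma \ref{lem:vector-field} for the curve $\wt{C}$.

Assume first that $v$, as a section of $T_S(B)$, vanishes along $\wt{C}$. Fix, independently of $C$, a divisor $A$ and an embedding $T_S\subseteq\cO_S(A)^{\oplus m}$. Then $B-\wt{C}+A$ is linearly equivalent to an effective divisor, so it has non-negative intersection with $\gamma$. Hence $\wt{C}\cdot\gamma\leq2(c_1+A\cdot\gamma)$, which gives \eqref{eq:half}.

Otherwise, $v$ spans a foliation tangent to $C$. Assume that infinitely many $Z_n$ are not tangent to it. Almost all of these are not contained in the zero locus of $v$, so their ideals are not preserved by $v$. The curve $\wt{C}$ has finitely many points on the exceptional divisor of $\mu$. Thus Lemma \ref{lem:tangency} and the inequality $\wt{Z}_n^2<0$ give a constant $e'$ such that
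\[
(\wt{C}-B)\cdot\wt{Z}_n\leq\#(C\cap Z_n)+e'
\]
for infinitely many $n$. Divide by $\deg Z_n$, which tends to infinity, and pass to the limit. Since $(\wt{C}-B)\cdot\gamma\geq\frac12\wt{C}\cdot\gamma-c_1$, we obtain \eqref{eq:half}.
\end{proof}

\begin{PROP}\label{prop:negative}
Assume that for every foliation $\cF$ on $X$ there are infinitely many negative curves not tangent to $\cF$. Fix a constant $c$, and let $\cC$ be the set of curves $C$ such that $\#(C\cap Z)\leq c\deg Z$ for every negative curve $Z\neq C$. Then $\cC$ is tame.
\end{PROP}

\begin{proof}
At most one foliation is tangent to almost all members of a given convergent sequence. Choose such a sequence. If it admits such a foliation $\cF$, choose also a second convergent sequence, made of negative curves not tangent to $\cF$. No foliation is tangent to almost all members of both sequences, and only finitely many curves are tangent to two distinct foliations. So for almost every $C\in\cC$, inequality \eqref{eq:half} holds for at least one of the chosen sequences. Its limit $\gamma$ then satisfies $\wt{C}\cdot\gamma\leq c'$, where $c'$ is independent of $C$.

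Let $A$ be an ample divisor on $S$, and put $\lambda=(\wt{C}\cdot\gamma)/(A\cdot\gamma)$. The class $\wt{C}-\lambda A$ is orthogonal to $\gamma$, so its square is non-positive by the Hodge Index Theorem. Hence $\wt{C}^2\leq2\lambda\,A\cdot\wt{C}$. The numbers $\lambda$ are bounded, so $\cC$ is tame by \eqref{eq:degree} and Lemma \ref{lem:small-square}.
\end{proof}

\section{Rigid surfaces}\label{sec:rigid}

In this section we prove Theorem \ref{thm:A}. Throughout, $X$ is a surface over $k=\Fp$, and $\phi\colon|X|\to|X'|$ is a homeomorphism onto a surface over an algebraically closed field $k'$. It induces bijections on points and on curves.

\subsection{Homeomorphisms respect bounded sets}

\begin{PROP}\label{prop:bounded}
Assume that $X$ satisfies condition \ref{item:A-fibration} or \ref{item:A-negative} of Theorem \ref{thm:A}. If $\cC'$ is a bounded set of curves on $X'$, then the set $\cC$ of their preimages on $X$ is bounded.
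\end{PROP}

\begin{proof}
By Lemmas \ref{lem:small-square} and \ref{lem:counting}, there is a finite union of curves $G'\subseteq X'$ such that $\deg Z'\leq\#(G'\cap Z')$ for every thin curve $Z'\subseteq X'$. If $Z\subseteq X$ is thin, then so is $\phi(Z)$, and therefore
\[
\deg\phi(Z)\leq\#(\phi^{-1}(G')\cap Z).
\]
By \eqref{eq:Bezout}, the right-hand side is at most a constant multiple of $\deg Z$, unless $Z$ is one of the finitely many components of $\phi^{-1}(G')$. So $\deg\phi(Z)/\deg Z$ is bounded on thin curves. Applying \eqref{eq:Bezout} on $X'$, we find a constant $c$ such that
\begin{equation}\label{eq:few-points}
\#(C\cap Z)=\#(\phi(C)\cap\phi(Z))\leq c\deg Z
\end{equation}
for every $C\in\cC$ and every thin curve $Z\neq C$.

We claim that $\cC$ is tame. In case \ref{item:A-fibration}, almost all fibres are supported on thin curves of bounded degree, so the claim follows from \eqref{eq:few-points} and Proposition \ref{prop:fibration}. In case \ref{item:A-negative}, negative curves are thin by Lemma \ref{lem:thin}\ref{item:Artin}, so it follows from \eqref{eq:few-points} and Proposition \ref{prop:negative}.

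Let $G\subseteq X$ be given by Lemma \ref{lem:counting} for $\cC$. For every $C\in\cC$ not contained in $G$,
\[
\deg C\leq\#(G\cap C)=\#(\phi(G)\cap\phi(C)).
\]
The last number is bounded by \eqref{eq:Bezout}, because $\cC'$ is bounded.
\end{proof}

\subsection{Recovering the ground field}

We use the following theorem of Poizat \cite[Theorem 4.15]{Poi}: \emph{an infinite field interpretable in an algebraically closed field $k$ is definably isomorphic to $k$}. Recall that definable sets, with parameters, are the same as constructible ones. An interpretable field is a quotient of a constructible set by a constructible equivalence relation, equipped with field operations whose graphs are constructible.

\begin{PROP}\label{prop:field}
Assume that the preimage under $\phi$ of every bounded set of curves is bounded. Then $k'\cong k$, and $\phi$ is induced by an isomorphism of schemes $X^{\perf}\to(X')^{\perf}$.
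\end{PROP}

\begin{proof}
\emph{Step 1: pencils give constructible relations.} Consider a pencil of hyperplane sections of $X'$ which has finite base locus and contains an integral member. Then almost all its members are integral. Let $C_t\subseteq X$ be the preimages of its members, and let $P$ be the preimage of the base locus. We claim that lying on the same $C_t$ is a constructible equivalence relation on $X\setminus P$.

The irreducible $C_t$ form a bounded set by assumption, so Lemma \ref{lem:pencil} gives a fibration $h\colon Y\to B$ contracting them. Remove finitely many $C_t$ from $X$, so that $Y\to X$ is an isomorphism over the remaining open set $V$, and the strict transform of each $C_t$ meeting $V$ supports a whole fibre of $h$. On $V$ the relation reads $h(x)=h(y)$. The finitely many remaining classes are constructible, which proves the claim.

\smallskip
\emph{Step 2: the field.} Choose general coordinates $s_0,\dots,s_N$ on the projective space containing $X'$. Then the hyperplane sections $s_0=0$ and $s_1=0$ are integral, and for each $i\geq2$ the map $(s_0:s_1:s_i)$ is a finite surjective morphism $X'\to\bP^2$. Let $U\subseteq X$ be the preimage of $\{s_0\neq0\}$, and put
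\[
\xi_i=(s_i/s_0)\circ\phi\colon U(k)\longrightarrow k'.
\]
Fix $i\geq2$, and write $\xi=\xi_1$, $\eta=\xi_i$. The map $(\xi,\eta)\colon U(k)\to(k')^2$ is surjective. Apply Step 1 to the pencils
\[
\langle s_0,s_1\rangle,\qquad\langle s_0,s_i\rangle,\qquad\langle s_0,s_i-s_1\rangle,\qquad\langle s_1,s_i\rangle.
\]
We see that having the same value of $\xi$, of $\eta$, of $\eta-\xi$, or of $(\xi:\eta)$ are four constructible relations. The last one is defined off the finite set $\xi=\eta=0$.

Let $\mathbb{K}$ be the quotient of $U(k)$ by the first relation. We identify it with $k'$ by means of $\xi$. Then the map $\eta\colon U(k)\to\mathbb{K}$ is definable. Indeed, the set $\{\xi=\eta\}$ is one class of the third relation, and $\eta(x)=\xi(y)$ for any point $y$ in it with $\eta(y)=\eta(x)$.

The field operations are definable, too. We have $a+b=c$ if and only if points with coordinates $(\xi,\eta)=(0,a)$ and $(b,c)$ are related by the third relation. For $b\neq0$, we have $ab=c$ if and only if points with coordinates $(1,a)$ and $(b,c)$ are related by the fourth one.

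Thus $\mathbb{K}$ is a field interpretable in $k$. By Poizat's theorem, there is a field isomorphism $\sigma_i\colon k'\to k$ such that $\sigma_i\circ\xi_1$ and $\sigma_i\circ\xi_i$ have constructible graphs. Put $\sigma=\sigma_2$. The graph of $\sigma\circ\sigma_i^{-1}$ is the image of $(\sigma_i\circ\xi_1,\sigma\circ\xi_1)$, so it is constructible. Hence $\sigma\circ\xi_i$ has constructible graph for every $i$.

\smallskip
\emph{Step 3: the morphism.} Regard $X'$ as a surface over $k$ by means of $\sigma$. A function with constructible graph coincides, on a dense open set, with a $p^e$-th root of a regular function. So after composing $\phi$ with a power of the Frobenius morphism of $X'$, we can assume that $\phi$ agrees with a rational map $\rho\colon X\dashrightarrow X'$ on a dense open set $V$.

Let $x$ be a point at which $\rho$ is regular. If a curve $C$ passes through $x$ and meets $V$, then $\rho(x)$ lies in the closed set $\phi(C)$. The only point common to all such curves is $x$, so $\rho(x)=\phi(x)$.

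Now let $x$ be one of the finitely many remaining points, and let $W'$ be an affine neighbourhood of $\phi(x)$. By the previous paragraph, $\rho$ maps the complement of a finite set in $\phi^{-1}(W')$ into $W'$. As $X$ is normal, $\rho$ extends to $x$.

Thus $\rho$ is a morphism, and it equals $\phi$ on points. A bijective morphism of normal projective varieties is finite and purely inseparable, so it induces an isomorphism of perfections.
\end{proof}

\begin{THM}[Theorem \ref{thm:A}]\label{thm:rigid}
Let $X$ be a surface over $\Fp$. Assume that $X$ admits a fibration, or that for every foliation $\cF$ on $X$ there are infinitely many negative curves not tangent to $\cF$. Then $X$ is rigid.
\end{THM}

\begin{proof}
Combine Propositions \ref{prop:bounded} and \ref{prop:field}.
\end{proof}

\begin{REM}[The remaining case]\label{rem:open}
Let $X_1\to X$ be a finite purely inseparable morphism of surfaces. Then $X_1$ and $X$ have the same topological space, the same negative curves and the same perfection. So $X$ is rigid as soon as some such $X_1$ satisfies the assumptions of Theorem \ref{thm:rigid}. In view of Theorem \ref{thm:flexible} below, rigidity is left undecided only if $X$ has no fibration, has infinitely many negative curves, and on every such $X_1$ almost all of them are tangent to one foliation.
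\end{REM}

\section{Surfaces which are not rigid}\label{sec:flexible}

In this section we prove Theorem \ref{thm:B}. We begin with the interpolation property responsible for the examples in \cite{WK,KLOS}. We include its proof for completeness.

\begin{LEM}[Interpolation]\label{lem:interpolation}
Let $Y$ be a surface over $\Fp$, and let $Z\subsetneq Y$ be a closed subset. Let $\Sigma\subseteq Z$ be a finite set which meets every curve contained in $Z$. Then there is a curve $D\subseteq Y$ with $D\cap Z=\Sigma$.
\end{LEM}

\begin{proof}
Give $Z$ its reduced structure, and let $Z_1$ be its one-dimensional part. To each branch $w$ of $Z_1$ at a point of $\Sigma$ assign a positive rational number $a_w$, in such a way that the numbers on each component of $Z_1$ add up to its degree. A function on the normalisation of $Z_1$ which vanishes to high order on all branches at a point is regular on $Z_1$ there. So for sufficiently divisible $m$ there is an effective Cartier divisor on $Z_1$, supported on $\Sigma\cap Z_1$, with order $ma_w$ on each branch $w$. It is numerically equivalent to $\cO_{Z_1}(m)$, and the difference is torsion.

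Hence for all sufficiently divisible $m$, the sheaf $\cO_Z(m)$ has a section whose zero set is $\Sigma$. For $m$ large it lifts to a section $s$ of $\cO_Y(m)$, and the sections of $\cO_Y(m)$ vanishing on $Z$ embed $Y\setminus Z$. Consider the linear system spanned by these sections and $s$. A general member meets $Z$ exactly in $\Sigma$, and it is irreducible on $Y\setminus Z$ by Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou}. Its support is the required curve.
\end{proof}

Let $X$ and $X'$ be as in Theorem \ref{thm:B}. We say that a homeomorphism $Z\to Z'$ between finite unions of curves on $X$ and $X'$ is \emph{admissible} if $Z\supseteq\Neg(X)$, $Z'\supseteq\Neg(X')$, and negative definite unions of curves in $Z$ and in $Z'$ correspond to each other. Negative curves then correspond to each other, too.

\begin{THM}[Theorem \ref{thm:B}]\label{thm:flexible}
Let $X$ and $X'$ be surfaces over $\Fp$ and $\overline{\mathbb{F}}_{p'}$, each with no fibration and finitely many negative curves.
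\begin{enumerate}
\item\label{item:restrict} Every homeomorphism $|X|\to|X'|$ restricts to an admissible one $\Neg(X)\to\Neg(X')$.
\item\label{item:extend} Every admissible homeomorphism extends to a homeomorphism $|X|\to|X'|$.
\item\label{item:not-rigid} The surface $X$ is not rigid.
\end{enumerate}
\end{THM}

\begin{proof}
\ref{item:restrict} It suffices to check that a finite union of curves is negative definite if and only if it is disjoint from infinitely many curves. One implication is Lemma \ref{lem:thin}\ref{item:Artin}. For the other, one of those infinitely many curves is not negative, so Lemma \ref{lem:thin}\ref{item:definite} applies.

\ref{item:extend} Let $\phi\colon Z\to Z'$ be admissible, and let $D\subseteq X$ be a curve not contained in $Z$, so $D^2\geq0$. We extend $\phi$ to $Z\cup D$. Put $\Sigma=D\cap Z$, and let $E$ be the union of the curves in $Z$ which miss $\Sigma$. By Lemma \ref{lem:thin}\ref{item:definite}, $E$ is negative definite, hence so is $\phi(E)$. Let $\pi\colon X'\to Y$ be its contraction, see Lemma \ref{lem:thin}\ref{item:Artin}.

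The set $\pi(\phi(\Sigma))$ meets every curve in $\pi(Z')$, and it is disjoint from $\pi(\phi(E))$. Lemma \ref{lem:interpolation} gives a curve on $Y$ meeting $\pi(Z')$ exactly in $\pi(\phi(\Sigma))$. Its preimage is a curve $D'\subseteq X'$ with $D'\cap Z'=\phi(\Sigma)$. The sets of points of $D\setminus\Sigma$ and $D'\setminus\phi(\Sigma)$ are countably infinite, and any bijection between them extends $\phi$ to a homeomorphism $Z\cup D\to Z'\cup D'$. It is admissible, since neither $D$ nor $D'$ is negative.

The roles of $X$ and $X'$ are symmetric, and each of them has countably many curves. Adding these curves alternately on the two sides, we obtain a bijection of points which induces a bijection of curves, that is, a homeomorphism.

\ref{item:not-rigid} Let $D$ be a curve with $D^2\geq0$. Choose a permutation of the points of $D\setminus\Neg(X)$ which has an infinite orbit, and extend it by the identity on $\Neg(X)$. By \ref{item:extend}, it extends further to a self-homeomorphism of $|X|$.

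On the other hand, an automorphism of the scheme $X^{\perf}$ acts on points through an automorphism of $\Fp$, followed by finitely many rational expressions in $p$-power roots of the coordinates. The coefficients of these expressions and of the equations of $X$ lie in a finite field $\mathbb{F}_q$. So the automorphism preserves each of the finite sets $X(\mathbb{F}_{q^r})$, and all its orbits are finite.
\end{proof}

Corollary \ref{cor:C} follows from Theorems \ref{thm:rigid} and \ref{thm:flexible}\ref{item:not-rigid}. For its second clause, note that every negative curve spans an extremal ray of the cone of curves, so a surface of Picard number at most two has at most two of them.

\section{Examples}\label{sec:examples}

All surfaces in this section are defined over $\Fp$.

\subsection{Surfaces with a fibration}

\begin{EXM}\label{ex:classical}
A smooth surface of Kodaira dimension $-\infty$ other than $\bP^2$ admits a fibration, and so does a smooth surface of Kodaira dimension $1$. All these surfaces are rigid. In particular, the spaces $|\bP^1\times\bP^1|$ for different primes are pairwise non-homeomorphic.

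An abelian surface has no negative curves, and it admits a fibration if and only if it contains an elliptic curve. So it is rigid if it is not simple, and homeomorphic to $\bP^2$ if it is simple.

Blowing up the base points of a general pencil of hyperplane sections makes any surface rigid.
\end{EXM}

\subsection{A rigid surface without a fibration}

\begin{EXM}\label{ex:Jacobian}
Assume $p\equiv1\pmod5$, and let $J$ be the Jacobian of the curve $y^2=x^5+1$. It has complex multiplication by $\bZ[\zeta_5]$, of primitive type, and $p$ splits completely in this ring. So $J$ is simple, with endomorphism ring $\bZ[\zeta_5]$. The principal polarisation identifies $\NS(J)$ with $\bZ[\epsilon]$, where $\epsilon=(1+\sqrt5)/2$. The intersection form becomes twice the norm form, and the automorphism $\epsilon$ of $J$ acts by multiplication by $\epsilon^2$. By Example \ref{ex:classical}, $J$ is homeomorphic to $\bP^2$. We claim that its blowup $X$ at the origin has no fibration, but is rigid.

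The intersection form of $X$ is $2N(\alpha)-m^2$, for $\alpha\in\bZ[\epsilon]$ and $m\in\bZ$. The prime $2$ is inert in $\bQ(\sqrt5)$, so it is not a norm, and this form has no non-trivial zero. Hence $X$ has no fibration.

Let $\Theta\subseteq J$ be the theta divisor defined by a Weierstrass point, and let $Z$ be its image under multiplication by $2$, cf.\ \cite{Ste}. The map $\Theta\to Z$ is birational, and $Z\equiv4\Theta$. The six Weierstrass points give a point of multiplicity $6$ at the origin. So the strict transforms of the curves $\epsilon^n(Z)$, $n\in\bZ$, have self-intersection $32-36=-4$. They are pairwise distinct, as their classes are.

Suppose that almost all of them are tangent to one foliation, which we view as a saturated line subsheaf $\cF\subseteq T_J$. Such a foliation is unique, so it is invariant under $\epsilon$, and $Z$ is tangent to it. Since $\epsilon$ fixes no non-zero class, $\cF$ is numerically trivial. As $T_J$ is trivial, $\cF$ is then spanned by a constant vector field. But the Gauss map of $\Theta$ is its canonical map, so neither it nor the Gauss map of $Z$ is constant, a contradiction. Thus $X$ satisfies condition \ref{item:A-negative} of Theorem \ref{thm:A}.
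\end{EXM}

\subsection{Negative curves tangent to a foliation}

The last example shows that the alternative in Proposition \ref{prop:half} cannot be dropped. This is the source of the exception in Remark \ref{rem:open}.

\begin{EXM}
Let $B$ be a smooth curve of genus at least two defined over $\mathbb{F}_q$, with Frobenius endomorphism $F$. On $X=B\times B$ take $H=H_0\boxtimes H_0$ for a very ample line bundle $H_0$. The graphs $Z_n$ of $F^n$, $n\geq1$, are negative curves tangent to the horizontal foliation, and $\deg Z_n=(1+q^n)\deg H_0$. Let $\gamma$ be the limit of a convergent subsequence.

Let $C_0$ be a general member of $|q^mH|$, and let $C$ be its preimage under $F^m\times\mathrm{id}$. For $n>m$ this morphism maps $Z_n$ bijectively onto $Z_{n-m}$, with degree $q^m$. Hence
\[
C\cdot Z_n=q^{2m}\deg Z_{n-m},\qquad\#(C\cap Z_n)=\#(C_0\cap Z_{n-m})\leq q^m\deg Z_{n-m}.
\]
So $C\cdot\gamma=q^m$, while the upper limit in \eqref{eq:half} is at most $1$. Thus \eqref{eq:half} fails for $m\gg0$. The surface $X$ is nonetheless rigid, because it admits a fibration.
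\end{EXM}

\end{document}
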